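\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Singular spectrum and positive Ricci curvature]
{Purely singular continuous spectrum for line-like manifolds of positive Ricci curvature}
\author{Claude}
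\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positive Ricci curvature does not force the Laplacian of a complete noncompact manifold to have any absolutely continuous spectrum. In each dimension $n\ge4$ we construct a complete metric of positive Ricci curvature on $\R^{n-2}\times S^2$ whose spectrum $[0,\infty)$ is purely singular continuous. Its curvature tends to zero and its injectivity radius tends to infinity. A symmetry reduction turns the manifold into a chain of decorations joined by necks, and the decorations send waves into modes that cannot pass the necks. We also prove that nonnegative Ricci curvature together with Euclidean volume growth implies that the absolutely continuous spectrum is $[0,\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

The influence of curvature on the spectrum of the Laplacian $H=-\Delta$ of a complete noncompact manifold has been studied for half a century. For nonnegative curvature, much of the work goes back to Yau's question whether the spectrum is purely continuous, as it is in Euclidean space. As a set, the spectrum is known: Wang \cite{Wa} proved that it equals $[0,\infty)$ whenever $\Ric\ge0$, see also \cite{LZ}. Far less is known about its type. Absence of eigenvalues and absolute continuity have been obtained under additional hypotheses, such as rotational symmetry, a pole, a sufficiently regular exhaustion function or decay of the curvature at a prescribed rate \cite{Es,EF,DG,Do1,Do2}.

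If only the Ricci curvature is positive, eigenvalues can occur. In the doubly warped products that go back to Nabonnand \cite{Na}, see \cite{PW}, a circle factor may shrink to a point at infinity, and the nonconstant Fourier modes then have discrete spectrum. The radial functions on these manifolds still carry absolutely continuous spectrum on all of $[0,\infty)$. This leaves a basic question. \emph{Does Wang's theorem hold for the absolutely continuous spectrum? Must a complete noncompact manifold with $\Ric\ge0$ have any absolutely continuous spectrum at all?} Laplace--Beltrami operators with singular continuous spectrum were constructed by Simon \cite{Si} and by Jitomirskaya and Liu \cite{JL}, but not under this curvature condition, and we know of no earlier answer.

We show here that the answer is negative in every dimension $n\ge4$. There is a complete metric with $\Ric>0$ whose Laplacian has \emph{neither eigenvalues nor absolutely continuous spectrum} (cf.\ Theorem~\ref{thm:main}). This is not caused by local degeneration, since balls of any fixed radius become Euclidean at infinity. On the other hand, the answer is positive if the volume growth is Euclidean, with no assumption on the decay of the curvature (cf.\ Theorem~\ref{thm:euclid}).

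Our starting point is the work of Hislop and Post \cite{HP} on radial tree-like quantum graphs. Using the symmetry reduction of \cite{So}, they replace such a graph by a family of line-like graphs, each a chain of decorations. The branching survives only as a weight. One-dimensional arguments, based on Wronskians, polynomial bounds on generalized eigenfunctions and averaging, then exclude continuous spectrum. We let a growing sphere $S^k$ play the role of the branching. It supplies positive Ricci curvature, but after the reduction it is almost invisible to the waves. What remains is a tube with cross-section $S^2$, which we may widen, narrow and decorate. Where the tube has radius of order $\sqrt r$, a small ripple of the metric resonantly transfers each low transverse mode to a high one. The high modes cannot pass the next neck, so no flux reaches infinity. In contrast to \cite{HP}, the construction is deterministic and we average over the energy.

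Several other ideas are borrowed. Sparse obstacles were used to destroy absolutely continuous spectrum by Pearson \cite{Pe} and by Simon and Spencer \cite{SS}. Slowly deformed cross-sections are a familiar tool for Ricci curvature, see e.g.\ \cite{CN}. The transfer between modes is a Rabi oscillation, as used in quantum control \cite{Ch}, and the reduction to an evolution equation in the radial variable appears in the study of slowly decaying potentials \cite{De2}. For such potentials, Becker and Yang \cite{BY} have recently disproved Simon's $L^2$ conjecture by a construction with lenses. Our a priori bound on generalized eigenfunctions is a version of an argument of Last and Simon \cite{LS}, combined with Gallagher's inequality \cite{Ga}. The proof of Theorem~\ref{thm:euclid} adapts the entropy method of \cite{DK,De1}.

The paper is organized as follows. Section~\ref{sec:red} introduces the metrics, computes their curvature and carries out the reduction. In Section~\ref{sec:sc} we build the decorations, assemble the manifold and determine its spectral type. Section~\ref{sec:euclid} treats Euclidean volume growth. The bounds on generalized eigenfunctions are proved in Appendix~\ref{app:ef}.

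\section{Line-like manifolds and their reduction}
\label{sec:red}

In this section we describe a class of metrics that is flexible enough for our purposes, and we reduce their Laplacians to operators on a half-infinite tube.

\subsection{Line-like metrics}

Fix $k\ge1$ and $n=k+3$. Let $M=\R^{k+1}\times S^2$, with polar coordinates $(r,\theta)\in(0,\infty)\times S^k$ on the first factor and $y\in S^2$. A prime denotes $\partial_r$ and a dot denotes $r\partial_r$.

\begin{definition}
Let $a(r)$, $\beta(r)>0$ and $p(r,y)$ be smooth real functions with $a=0$, $\beta=r^2$ and $p=0$ for small $r$. Define $h$ and $f$ by
\[
 \dot h=ah,\quad h(0)=1,\qquad rf''=-\beta f',\quad f(0)=0,\quad f'(0)=1,
\]
and put $w=\log h+p$. The associated \emph{line-like metric} is
\begin{equation}\label{eq:metric}
 g=\mathrm dr^2+\e^{2w(r,y)}g_{S^2}+f(r)^2g_{S^k}.
\end{equation}
We call $p$ the \emph{decoration}.
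\end{definition}

Near $r=0$ we have $f'=\e^{-r^2/2}$, so $g$ is smooth on $M$. It is complete because $r$ is proper and $|\nabla r|=1$. Since $f$ is increasing and concave, $0<f'\le1$, and $\alpha:=\dot f/f$ lies in $(0,1]$. Moreover,
\begin{equation}\label{eq:alpha}
 \dot\alpha=\alpha(1-\alpha-\beta).
\end{equation}
Thus, while $\beta=\frac12$, the inequality $\alpha\ge\frac25$ persists once it holds. If $\beta=\frac12$ on a half-line, then $\alpha\to\frac12$ and $f\to\infty$.

\subsection{Curvature}

Let $|p|_2$ be the supremum of $p$ and of its derivatives of order at most two with respect to $\log r$ and $y$.

\begin{assumption}\label{ass}
There is $r_1\ge10\sqrt k$ such that $a=0$ and $p=0$ for $r\le r_1$. For $r\ge r_1$ we have $|\dot a|\le\frac1{100}$ and $\frac12\le\beta\le3$, and at each such radius one of the following holds:
\begin{enumerate}
\item[(A)] $p$ vanishes nearby, $|a|\le\frac1{20}$, $\beta=\frac12$ and $\alpha\ge\frac25$;
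\item[(B)] $p$ vanishes nearby, $\frac1{20}\le a\le\frac34$ and $\beta>2a$;
\item[(C)] $a=\frac12$, $\dot a=0$, $\beta=3$ and $|p|_2\le\frac1{100}$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:ric}
Under Assumption~\ref{ass} we have $\Ric>0$ on $M$. For $r\ge r_1$ the curvature tensor is bounded by $C(h^{-2}+f^{-2})$.
\end{lemma}

\begin{proof}
The shape operator of a level set of $r$ is $w'$ on $TS^2$ and $f'/f$ on $TS^k$. The Gauss curvature of $\e^{2w}g_{S^2}$ is $\e^{-2w}(1-\Delta_yp)$. Put $b=\dot w=a+\dot p$ and $X=r\e^{-w}$. For unit vectors $U\in TS^2$ and $V\in TS^k$, the Riccati, Gauss and Codazzi equations give
\begin{align*}
 r^2\Ric(\partial_r,\partial_r)&=k\alpha\beta+2(b-b^2-\dot b),\\
 r^2\Ric(V,V)&=\alpha(\beta-2b)+(k-1)r^2f^{-2}(1-f'^2),\\
 r^2\Ric(U,U)&=X^2(1-\Delta_yp)-(\dot b-b+2b^2+k\alpha b),\\
 r^2|\Ric(\partial_r,U)|&=r^2|U(w')|\le X|\nabla_y\dot p|.
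\end{align*}
The other mixed components vanish. For $r\le r_1$ we have $b=0$, and positivity is immediate. It includes $r=0$, where $\alpha\beta/r^2\to1$.

Let $r\ge r_1$. Since $a<1$, the ratio $r/h$ increases, so $X^2\ge98k$. The last bracket in the third line is at most $k+3$. Hence $r^2\Ric(U,U)\ge X^2/2$. Also $\beta>2b$ in all three cases, so $\Ric(V,V)>0$. Finally, $r^2\Ric(\partial_r,\partial_r)$ is at least $\frac15-\frac18$ in case (A), at least $2(\frac{19}{400}-\frac1{100})$ in case (B), and at least $\frac25$ in case (C). The mixed term occurs only in case (C). There it is at most $X/100$, and $(X/100)^2<\frac25\cdot X^2/2$. Thus $\Ric>0$.

The same three equations bound the curvature tensor by $C(h^{-2}+f^{-2}+r^{-2})$, and $f\le r$.
\end{proof}

\subsection{Symmetry reduction}

Let $L=-\Delta_{S^2}$, with eigenvalues $\lambda_l=l(l+1)$. Let $Z$ run through a real orthonormal basis of spherical harmonics on $S^k$, with $-\Delta_{S^k}Z=\mu Z$. Put $s=\e^wf^{k/2}$.

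\begin{lemma}\label{lem:red}
The maps $\psi\mapsto s^{-1}\psi Z$ are isometries from $L^2((0,\infty)\times S^2,\mathrm dr\dd y)$ onto orthogonal subspaces that reduce $H$ and span $L^2(M)$. On these subspaces $H$ acts as
\begin{equation}\label{eq:Hmu}
 H_\mu=-\partial_r^2+h^{-2}\e^{-p}L\e^{-p}+q,\qquad q=\frac{s''}{s}+\frac{\mu}{f^2}.
\end{equation}
Under Assumption~\ref{ass} we have $|s''/s|\le Cr^{-2}$ for $r\ge r_1$, with $C=C(k)$.
\end{lemma}

\begin{proof}
The volume element is $s^2\dd r\dd y\dd\theta$, and
\[
 H=-\partial_r^2-2(s'/s)\partial_r+\e^{-2w}L-f^{-2}\Delta_{S^k}.
\]
Separating $\theta$ and conjugating by $s$ gives \eqref{eq:Hmu}. The bound follows from $\dot s/s=b+k\alpha/2$ and \eqref{eq:alpha}.
\end{proof}

\begin{remark}
If $p=0$ everywhere, the functions of $r$ alone give a half-line operator with a potential that is integrable at infinity. Then $H$ has absolutely continuous spectrum $[0,\infty)$. Decorations that break the symmetry of $S^2$ are therefore indispensable.
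\end{remark}

\subsection{Wronskians and fluxes}

Let $\psi$ solve $H_\mu\psi=E\psi$ in some range of $r$, with $E$ real. For smooth $u$, the \emph{Wronskian} $W_r(u,\psi)=\int_{S^2}(u\psi'-u'\psi)\dd y$ satisfies
\begin{equation}\label{eq:wr}
 \partial_rW_r(u,\psi)=\int_{S^2}\psi\,(H_\mu-E)u\dd y .
\end{equation}

Let $\{Y_{l,\nu}\}_{|\nu|\le l}$ be the standard real orthonormal basis of spherical harmonics on $S^2$. For a basis element $Y$ we put
\[
 \psi_Y(r)=\int_{S^2}\psi Y\dd y,\qquad \Phi_Y(r)=\Im\bigl(\overline{\psi_Y}\,\psi_Y'\bigr),
\]
and call $\Phi_Y$ the \emph{flux in the mode $Y$}. Suppose that near some radius $u=\e^{\im\phi(r)}Y$ with $\phi$ real. Then $|W_r(u,\psi)|=|\psi_Y'-\im\phi'\psi_Y|$ and $|W_r(\bar u,\psi)|=|\psi_Y'+\im\phi'\psi_Y|$. Hence
\begin{equation}\label{eq:flux}
 4\phi'(r)\,\Phi_Y(r)=|W_r(\bar u,\psi)|^2-|W_r(u,\psi)|^2 .
\end{equation}

On an interval where $p=0$ the modes decouple. If $Y$ has degree $l$, then
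\begin{equation}\label{eq:ode}
 \psi_Y''=(\lambda_lh^{-2}+q-E)\psi_Y ,
\end{equation}
and $\Phi_Y$ is constant. A neck suppresses this constant.

\begin{lemma}\label{lem:neck}
Suppose that $p=0$ and $\lambda_lh^{-2}+q-E\ge1$ on $[\rho/2,3\rho/2]$. Then, on this interval and for $Y$ of degree $l$,
\[
 4\bigl(\sinh(\rho/2)-\rho/2\bigr)\,|\Phi_Y|\le\int_{\rho/2}^{3\rho/2}|\psi_Y|^2\dd r .
\]
\end{lemma}

\begin{proof}
The function $v=|\psi_Y|^2$ satisfies $v''\ge2|\psi_Y'|^2+2v\ge v+2|\Phi_Y|$. Hence $v_1(t)=v(\rho+t)+v(\rho-t)+4|\Phi_Y|$ satisfies $v_1''\ge v_1$, $v_1'(0)=0$ and $v_1(0)\ge4|\Phi_Y|$. It follows that $v_1(t)\ge4|\Phi_Y|\cosh t$. Integrate over $0\le t\le\rho/2$.
\end{proof}

\section{Decorated manifolds and singular continuous spectrum}
\label{sec:sc}

\subsection{The decorations}

Where $h^2=r/\kappa_0$, a wave $\e^{\im\kappa_0r}A$ is governed, to leading order, by the equation $\mathcal RA=0$, with
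\[
 \mathcal R=\im\partial_t-\tfrac12\e^{-p}L\e^{-p},\qquad t=\log r+\mathrm{const}.
\]
We first find a small decoration for which this equation carries all low modes to high ones. Put $\omega_l=\lambda_l/2$. In this subsection $\|\cdot\|$ is the norm of $L^2(S^2)$.

\begin{lemma}\label{lem:deco}
Let $N\in\N$ and $\eps>0$. There are an integer $T\ge1$, distinct integers $0^*,\dots,N^*>N$, and a smooth real function $p(t,y)$ with compact support in $(0,T)\times S^2$ and $|p|_2\le\eps$, with the following property. For each $Y=Y_{l,\nu}$ with $l\le N$, put $Y^*=Y_{l^*,\nu}$. Then there is a smooth function $A_Y$ on $\R\times S^2$ such that
\begin{gather*}
 A_Y=\e^{-\im\omega_lt}Y\quad(t\le0),\qquad
 A_Y=\im\,\e^{-\im\omega_{l^*}t}Y^*\quad(t\ge T),\\
 \|A_Y(t)\|\le2,\qquad \|\mathcal RA_Y(t)\|\le\eps/T\qquad(t\in\R).
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Choice of the frequencies.} Write $\Omega_i=\omega_{i^*}-\omega_i$. We choose $0^*<\dots<N^*$ so that, for $l,i\le N$, the only numbers among
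\[
 \omega_l\pm\Omega_i,\qquad \omega_{l^*}\pm\Omega_i
\]
that are eigenvalues of $L/2$ are $\omega_l+\Omega_l=\omega_{l^*}$ and $\omega_{l^*}-\Omega_l=\omega_l$.

Suppose that $l^*$ has been chosen for $l<i$. Apart from the two permitted numbers, those that involve $i^*$ and no later choice are of three kinds.
\begin{itemize}
\item Numbers of the form $\mathrm{const}-\omega_{i^*}$. They are negative for large $i^*$.
\item Numbers that differ from $\omega_{i^*}$ by a fixed nonzero amount. They are not eigenvalues for large $i^*$, because the gaps between eigenvalues tend to infinity.
\item The number $2\omega_{i^*}-\omega_i$. Since $8\omega_l+1=(2l+1)^2$, it can be an eigenvalue only if $\bigl(2(2i^*+1)^2-(2i+1)^2\bigr)^{1/2}$ is an integer. The increments of this expression in $i^*$ tend to $2\sqrt2$, so it is not an integer for two consecutive large values of $i^*$.
\end{itemize}
Thus a suitable $i^*$ exists.

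\emph{Choice of the couplings.} We have $Y_{l,\nu}=\Theta_{l,|\nu|}(y_3)$ times a normalized trigonometric function of the longitude, where $\Theta_{l,\nu}$ is an associated Legendre function. For $0\le\nu\le l$, the product $\Theta_{l,\nu}\Theta_{l^*,\nu}$ is a polynomial with a zero of exact order $\nu$ at $y_3=1$. These $l+1$ polynomials are therefore linearly independent. So there is a real polynomial $Q_l(y_3)$ such that $B_l=\frac12(Q_lL+LQ_l)$ satisfies
\begin{equation}\label{eq:coupling}
 \langle Y_{l^*,\nu},B_lY_{l,\nu}\rangle=(\omega_l+\omega_{l^*})\int_{-1}^1Q_l\,\Theta_{l,|\nu|}\Theta_{l^*,|\nu|}\dd y_3=2
 \qquad(|\nu|\le l).
\end{equation}
Each $B_l$ is symmetric, preserves the index $\nu$, and maps a spherical harmonic to a finite sum of spherical harmonics.

\emph{The approximate solution.} Fix a smooth real function $\vartheta$ that goes from $0$ to $\pi/2$ and whose derivative $\gamma$ has compact support in $(0,1)$. With $\delta=1/T$, put
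\[
 p=\delta\,\gamma(\delta t)\sum_{i\le N}\cos(\Omega_it)\,Q_i(y_3).
\]
Then $|p|_2=O(\delta)$. On any fixed finite-dimensional space of spherical harmonics,
\[
 \mathcal R=\im\partial_t-\tfrac12L+\delta\gamma(\delta t)\sum_{i\le N}\cos(\Omega_it)B_i+O(\delta^2).
\]
Let
\[
 A^0=\cos\vartheta(\delta t)\,\e^{-\im\omega_lt}Y+\im\sin\vartheta(\delta t)\,\e^{-\im\omega_{l^*}t}Y^*.
\]
Then
\begin{equation}\label{eq:rabi}
 (\im\partial_t-\tfrac12L)A^0=-\delta\gamma\bigl(\im\sin\vartheta\,\e^{-\im\omega_lt}Y+\cos\vartheta\,\e^{-\im\omega_{l^*}t}Y^*\bigr).
\end{equation}
The expression $\delta\gamma\sum_i\cos(\Omega_it)B_iA^0$ is a finite sum of terms
\[
 \delta\,c(\delta t)\,\e^{-\im\omega t}Y_{l_1,\nu},\qquad c\in C_c^\infty(0,1).
\]
By the choice of the frequencies, only two of them have $\omega=\omega_{l_1}$. By \eqref{eq:coupling}, these two cancel \eqref{eq:rabi}. For each of the other terms, add
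\[
 -\delta\,c(\delta t)\,(\omega-\omega_{l_1})^{-1}\e^{-\im\omega t}Y_{l_1,\nu}
\]
to $A^0$, and call the result $A_Y$. Then $\|\mathcal RA_Y\|=O(\delta^2)$, uniformly in $t$. All assertions follow for large $T$.
\end{proof}

\subsection{Resting ends}

We say that the metric \emph{rests} where $(a,\beta)=(\frac1{20},\frac12)$ and $p=0$. If it rests on a half-line, then $h$ and $f$ increase to infinity.

\begin{lemma}\label{lem:rest}
If a metric satisfies Assumption~\ref{ass} and rests for all large $r$, then its Laplacian has no eigenvalues.
\end{lemma}

\begin{proof}
The volume is infinite, so $0$ is not an eigenvalue. Let $E>0$ be an eigenvalue. By Lemma~\ref{lem:red} and \eqref{eq:ode}, each component $v=\psi_Y$ of an eigenfunction satisfies $v''=(V_1+V_2-E)v$ on the resting end. Here $V_1=\lambda_lh^{-2}+\mu f^{-2}$ decreases to zero and $V_2=O(r^{-2})$. For large $r$, the positive quadratic form $\mathcal E=|v'|^2+(E-V_1)|v|^2$ satisfies $\mathcal E'\ge-Cr^{-2}\mathcal E$. So $\mathcal E$ is bounded away from zero unless $v=0$. As $v$ and $v'$ are square integrable, $v=0$. The eigenfunction thus vanishes on the end, and hence everywhere by unique continuation.
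\end{proof}

\subsection{The construction}
\label{sec:constr}

To \emph{move} $a$ or $\beta$ means to change it monotonically to a new constant value along a fixed smooth profile in $\log r$, with $|\dot a|\le\frac1{100}$, while the other parameter stays constant. Only finitely many kinds of moves occur, so each changes $\log r$ and $\log h$ by a bounded amount. Fix also a sequence of real functions $\varphi_1,\varphi_2,\ldots\in C_c^\infty(M)$ that is total in $L^2(M)$ for every metric.

We start with $a=0$, $p=0$ and a positive $\beta$ that equals $r^2$ near $0$ and $\frac12$ for $r\ge1$. We choose $r_1\ge10\sqrt k$ with $\alpha(r_1)\ge\frac25$, and then move $a$ to $\frac1{20}$.

The remainder of the metric consists of \emph{stages} $j=1,2,\dots$. For stage $j$ apply Lemma~\ref{lem:deco} with
\begin{equation}\label{eq:par}
 N=j^2,\qquad \eps=\frac1{100\,j\,(N+1)^2}.
\end{equation}
Let $D\ge1$ bound $\|\partial_tA_Y\|$ and $\|\partial_t^2A_Y\|$ for all $t$ and all $Y$ of degree at most $N$. Put
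\[
 \sigma=\frac{\eps}{TD}.
\]
Stage $j$ consists of one \emph{cell} for each $\kappa_0\in\{\sigma,2\sigma,\dots\}\cap(0,j]$. We number all cells consecutively. The $i$th cell is built in five steps, with $p=0$ except in Step~4.

\smallskip
\emph{Step 1 (rest).} Let the metric rest until $\alpha\ge\frac25$ and $f^2\ge j/\sigma$, and until $h$, and hence $r$, is as large as Steps~2 and~3 require. Let $H^{(i)}$ be the Laplacian obtained by resting forever. By Lemma~\ref{lem:rest} and Wiener's theorem, there is $t_i\ge i$ with
\begin{equation}\label{eq:wiener}
 \frac1{t_i}\int_0^{t_i}\bigl|\bigl\langle\varphi_l,\cos\bigl(t\sqrt{H^{(i)}}\bigr)\varphi_l\bigr\rangle\bigr|^2\dd t\le\frac1i
 \qquad(l\le i).
\end{equation}
Continue to rest until $r$ exceeds its maximum on the supports of $\varphi_1,\dots,\varphi_i$ by more than $t_i$.

\emph{Step 2 (neck).} Move $a$ to $-\frac1{20}$. After a long enough rest, $h>j$ at this point. Keep the parameters fixed until $h=j$, say at $r=\rho/2$, and further until $r=3\rho/2$. We may assume $\rho\ge j$. Move $a$ back to $\frac1{20}$. We call $[\rho/2,3\rho/2]$ the \emph{neck} of the cell. On it, $h\le j$.

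\emph{Step 3 (tuning).} Move $\beta$ to $3$ and then $a$ to $\frac34$. Keep these values for a while, and then move $a$ to $\frac12$. At the start of this step $h$ is comparable to $j$, so $r/h^2$ is as large as we wish. The derivative of $\log(r/h^2)$ with respect to $\log r$ is $1-2a$. We can therefore choose the time spent at $a=\frac34$ so that, at the end of the step,
\begin{equation}\label{eq:tuned}
 h^{-2}=\kappa_0/r .
\end{equation}

\emph{Step 4 (decoration).} Keep $(a,\beta)=(\frac12,3)$, so that \eqref{eq:tuned} persists. Now $f'$ is a multiple of $r^{-3}$, so $f=f_*-cr^{-2}$ with constants $c>0$ and $f_*^2\ge j/\sigma$. Choose $R\ge1/\sigma$ so large that $R/\e$ lies in this step and
\begin{equation}\label{eq:R}
 r\,|f^{-2}-f_*^{-2}|\le\eps/T\qquad(r\ge R/\e).
\end{equation}
Insert the decoration $p(t,y)$ of Lemma~\ref{lem:deco}, with $t=\log(r/R)$, between $R$ and $R_+:=R\e^T$.

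\emph{Step 5 (return).} Move $a$ to $\frac1{20}$ and then $\beta$ to $\frac12$.
\smallskip

For the rest of this section, $g$ denotes the resulting metric.

\begin{lemma}\label{lem:geom}
The metric $g$ satisfies Assumption~\ref{ass}. Its curvature tends to zero and its injectivity radius tends to infinity as $r\to\infty$. Its Laplacian has spectrum $[0,\infty)$ and no eigenvalues.
\end{lemma}

\begin{proof}
Case (A) holds during the initial move and in Step~2. Case (B) holds in Steps~1, 3 and~5, and case (C) in Step~4.

From Step~2 of a cell of stage $j$ until Step~2 of the next cell we have $h\ge cj$, with an absolute constant $c>0$. Hence $h\to\infty$. Also $f\to\infty$, so the curvature tends to zero by Lemma~\ref{lem:ric}. On a distant ball of any fixed radius $d$, the metric is uniformly close to the product of a line with two large round spheres. The volume of the ball is thus at least $c_1d^n$, and its curvature is at most $d^{-2}$ in absolute value. By \cite[Section~4]{CGT}, these two bounds imply that the injectivity radius at the center is at least $c_2d$, with $c_2$ independent of $d$.

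Let $\chi\in C_c^\infty(\frac12,\frac32)$ be nonzero and $\kappa\ge0$. The functions $\e^{\im\kappa r}\chi(r/\rho)$ on the necks form a Weyl sequence for $H_0$ at the energy $\kappa^2$. So the spectrum is $[0,\infty)$.

By finite propagation speed, \eqref{eq:wiener} remains true with $H$ in place of $H^{(i)}$. Letting $i\to\infty$ and applying Wiener's theorem again, we see that the spectral measure of each $\varphi_l$ has no atoms.
\end{proof}

\subsection{The flux through a decoration}
\label{sec:fluxdeco}

Suppose that $H$ has some absolutely continuous spectrum. By Lemma~\ref{lem:ef} there are then a value of $\mu$, a compact interval $I\subset(0,\infty)$, a set $S\subset I$ of positive Lebesgue measure $|S|$, a constant $K$, and solutions $\psi_E$, $E\in S$, of $H_\mu\psi_E=E\psi_E$ for large $r$, such that
\begin{equation}\label{eq:ef}
 \|(1+r)^{-n}\psi_E\|_{L^2}\le K,\qquad \sum_Y\Phi_Y(r)\ge1/K\quad\text{for large $r$}.
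\end{equation}
Here $\Phi_Y$ refers to $\psi_E$, and ``large'' is uniform in $E$. From now on, constants $C$ may depend on these data, but not on the stage or the cell. For a cell with parameters $\kappa_0$ and $\sigma$ we put
\[
 S(\kappa_0)=\{E\in S:\ |\sqrt E-\kappa_0|\le\sigma\}.
\]

\begin{lemma}\label{lem:cell}
Let $j$ be large. For every cell of stage $j$ and every $Y$ of degree at most $N$,
\[
 \int_{S(\kappa_0)}|\Phi_Y(R)|\dd E\le2\int_{S(\kappa_0)}|\Phi_{Y^*}(R_+)|\dd E+C\eps\sigma .
\]
\end{lemma}

\begin{proof}
We may assume that $S(\kappa_0)\ne\emptyset$. Then $\kappa_0$ lies in a fixed compact subset of $(0,\infty)$. For $E\in S(\kappa_0)$ put $\kappa=(E-\mu f_*^{-2})^{1/2}$. Since $f_*^{-2}\le\sigma/j$, we have
\[
 \kappa\in J:=[\kappa_0-2\sigma,\kappa_0+2\sigma]
\]
for large $j$. Let $A=A_Y$ and $u=\e^{\im\kappa r}A(t,y)$, where $t=\log(r/R)$. On $[R/\e,R_+]$, equations \eqref{eq:Hmu} and \eqref{eq:tuned} give
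\begin{equation}\label{eq:res}
 (H_\mu-E)u=\e^{\im\kappa r}r^{-1}\bigl(F_0+(\kappa-\kappa_0)F_1\bigr),
\end{equation}
where
\[
 F_0=-2\kappa_0\mathcal RA+r^{-1}(\dot A-\ddot A)+r(q-\mu f_*^{-2})A,\qquad F_1=-2\im\dot A .
\]
Neither $F_0$ nor $F_1$ depends on $E$. By Lemmas~\ref{lem:red} and~\ref{lem:deco}, by \eqref{eq:R}, and since $D/R\le\sigma D=\eps/T$, we have
\[
 \|F_0(r)\|_{L^2(S^2)}+\sigma\|F_1(r)\|_{L^2(S^2)}\le C\eps/T .
\]

Integrate \eqref{eq:wr} over $[R,R_+]$, and split this interval into the $T$ blocks $[R\e^i,R\e^{i+1}]$. Lemma~\ref{lem:sieve} applies to each block, because $|J|R/\e\ge1$. It yields
\begin{equation}\label{eq:W1}
 \bigl\|W_{R_+}(u,\psi_E)-W_R(u,\psi_E)\bigr\|_{L^2(S(\kappa_0),\mathrm dE)}\le T\cdot\frac{C\eps}{T}\,|J|^{1/2}\le C\eps\sqrt\sigma .
\end{equation}

Next let $\chi(t)$ be a fixed smooth function that vanishes near $t=-1$ and equals $1$ near $t=0$. On the single block $[R/\e,R]$, formula \eqref{eq:res} holds with $\chi A$ in place of $A$, and then $\|F_0\|+\sigma\|F_1\|\le C$. Hence \eqref{eq:wr} and Lemma~\ref{lem:sieve} give
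\begin{equation}\label{eq:W2}
 \|W_R(u,\psi_E)\|_{L^2(S(\kappa_0),\mathrm dE)}\le C\sqrt\sigma .
\end{equation}
Since $H_\mu$ is real, \eqref{eq:W1} and \eqref{eq:W2} also hold for $\bar u$.

At $r=R$ the function $u$ is a unimodular multiple of $Y$, with phase derivative $\kappa_1=\kappa-\omega_l/R$. At $r=R_+$ it is a unimodular multiple of $Y^*$, with phase derivative $\kappa_2=\kappa-\omega_{l^*}/R_+$. As $\omega_l,\omega_{l^*}\le D$, both numbers lie in $[\kappa/2,\kappa]$ for large $j$. By \eqref{eq:flux}, \eqref{eq:W1}, \eqref{eq:W2} and the Cauchy--Schwarz inequality,
\[
 \int_{S(\kappa_0)}\bigl|\kappa_1\Phi_Y(R)-\kappa_2\Phi_{Y^*}(R_+)\bigr|\dd E\le C\eps\sigma .
\]
This implies the assertion.
\end{proof}

\subsection{The spectral type}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
For every $n\ge4$ there is a smooth complete Riemannian metric on $\R^{n-2}\times S^2$ with the following properties:
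\begin{enumerate}
\item the Ricci curvature is positive everywhere;
\item at infinity, the sectional curvatures tend to zero and the injectivity radius tends to infinity;
\item the spectrum of the Laplacian is $[0,\infty)$ and is purely singular continuous.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the metric of Section~\ref{sec:constr}. By Lemmas~\ref{lem:ric} and~\ref{lem:geom}, it only remains to exclude absolutely continuous spectrum. Suppose that there is some, and use the notation of Section~\ref{sec:fluxdeco}.

Consider a cell of stage $j$, with $j$ large. On its neck and on the neck of the next cell we have $h\le j+1$. For degrees $l>N=j^2$ and $E\in I$ it follows that
\[
 \lambda_lh^{-2}+q-E\ge\frac{j^4}{(j+1)^2}-C\ge1
\]
on both necks. The decoration vanishes between the first neck and $R$, and between $R_+$ and the second neck, so each $\Phi_Y$ is constant on these two intervals. Summing Lemma~\ref{lem:neck} over the modes and using \eqref{eq:ef}, we obtain
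\begin{equation}\label{eq:closed}
 \sum_{\deg Y>N}\bigl(|\Phi_Y(R)|+|\Phi_Y(R_+)|\bigr)\le\eta_j:=C\sup_{\rho\ge j}\rho^{2n}\e^{-\rho/2}
 \qquad(E\in S).
\end{equation}
Note that $\eta_j\to0$.

The map $Y\mapsto Y^*$ is injective and takes values in degrees greater than $N$. Hence \eqref{eq:ef}, \eqref{eq:closed} and Lemma~\ref{lem:cell} give
\[
 \frac{|S(\kappa_0)|}{K}\le\int_{S(\kappa_0)}\sum_Y|\Phi_Y(R)|\dd E
 \le3\eta_j|S(\kappa_0)|+C(N+1)^2\eps\sigma .
\]
By \eqref{eq:par}, it follows that $|S(\kappa_0)|\le C\sigma/j$ for large $j$. The sets $S(\kappa_0)$ of stage $j$ cover $S$, and at most $C/\sigma$ of them are nonempty. Therefore $|S|\le C/j$ for all large $j$. This contradicts $|S|>0$.
\end{proof}

\begin{remark}
The construction needs both spheres, and so does not reach dimensions two and three. The metric has some negative sectional curvatures, so the theorem says nothing about Yau's question for nonnegative sectional curvature. We also do not know whether $\Ric\ge0$ is compatible with pure point spectrum.
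\end{remark}

\section{Manifolds with Euclidean volume growth}
\label{sec:euclid}

In the example above, the cross-section $S^2$ is much smaller than $r$. We now show that some collapsing at large scales is necessary.

\begin{theorem}\label{thm:euclid}
Let $M$ be a complete $n$-dimensional manifold with $\Ric\ge0$ and $\lim_{R\to\infty}R^{-n}\vol B(o,R)>0$. Let $\varphi\in C_c^\infty(B(o,1))$ be nonnegative and nonzero. Then the absolutely continuous part of the spectral measure of $\varphi$ has positive density at almost every $E>0$. In particular, the absolutely continuous spectrum of $-\Delta$ is $[0,\infty)$.
\end{theorem}

\begin{proof}
Let $r=d(o,\cdot)$ and $m(z)=\langle\varphi,(H-z)^{-1}\varphi\rangle$. The function $v(t)=\cos(t\sqrt H)\varphi$ has norm at most $\|\varphi\|$ and vanishes where $t<r-1$. For $\Im\zeta>0$, the function $u_\zeta=(H-\zeta^2)^{-1}\varphi$ satisfies $-\im\zeta u_\zeta=\int_0^\infty\e^{\im\zeta t}v(t)\dd t$. For large $R$, let $\chi_R$ be the indicator function of $\{R\le r\le2R\}$, and put
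\begin{align*}
 \Psi_R(\zeta)&=-\im\zeta\,R^{-1/2}\chi_R\,\e^{-\im\zeta(r-1)}u_\zeta\\
 &=R^{-1/2}\chi_R\int_0^\infty\e^{\im\zeta\tau}v(\tau+r-1,\cdot)\dd\tau .
\end{align*}
By the Paley--Wiener and Plancherel theorems, $G_R(\zeta)=\Psi_R(\zeta+\im/R)$ belongs to the $L^2(M)$-valued Hardy space of the upper half-plane, and
\begin{equation}\label{eq:hardy}
 \int_\R\|G_R(\xi)\|^2\dd\xi\le\frac{2\pi\e^4}{R}\int_0^\infty\e^{-2t/R}\|v(t)\|^2\dd t\le\pi\e^4\|\varphi\|^2 .
\end{equation}
For $\xi>0$ and $\zeta=\xi+\im/R$ we have $\Im m(\zeta^2)=2\xi R^{-1}\|u_\zeta\|^2$. Hence
\begin{equation}\label{eq:bdry}
 \|G_R(\xi)\|^2\le\e^4|\zeta|^2(2\xi)^{-1}\Im m(\zeta^2).
\end{equation}

By the theorem of Cheeger and Yau \cite{CY}, the heat kernel of $M$ is at least $(4\pi t)^{-n/2}\e^{-d^2/4t}$, where $d$ is the distance between its arguments. Multiply by $\e^{-\kappa^2t}$ and integrate over $0\le t-d/(2\kappa)\le\sqrt d$. This gives $u_{\im\kappa}\ge c\,r^{-(n-1)/2}\e^{-\kappa r}$ for large $r$, uniformly for $1\le\kappa\le2$. Taking $\kappa=1+1/R$, we find
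\[
 \|G_R(\im)\|^2\ge c'R^{-n}\vol\{R\le r\le2R\}\ge c''>0
\]
for large $R$. Jensen's inequality for the Hardy space now yields
\[
 \int_\R\log\|G_R(\xi)\|\,\frac{\mathrm d\xi}{\pi(1+\xi^2)}\ge\log\|G_R(\im)\|\ge-C .
\]
By \eqref{eq:hardy}, the positive part of the integrand has bounded integral. So the same is true of the negative part.

Suppose that the nontangential boundary value $\Im m(\xi^2+\im0)$ vanishes for a set of $\xi>0$ of positive measure. By \eqref{eq:bdry}, $\|G_R(\xi)\|\to0$ on this set as $R\to\infty$. This contradicts Fatou's lemma. Since $\pi^{-1}\Im m(E+\im0)$ is the density in question, the proof is complete.
\end{proof}

\appendix

\section{Bounds on generalized eigenfunctions}
\label{app:ef}

Here $H$ is the Laplacian of the metric of Section~\ref{sec:constr}. We use only Lemmas~\ref{lem:ric}, \ref{lem:red} and~\ref{lem:geom}.

\begin{lemma}\label{lem:ef}
Suppose that $H$ has some absolutely continuous spectrum. Then there are $\mu$, a function $\varphi_0\in C_c^\infty((0,\infty)\times S^2)$, a compact interval $I\subset(0,\infty)$, a set $S\subset I$ with $|S|>0$, and smooth solutions $\psi_E$, $E\in S$, of $(H_\mu-E)\psi_E=\varphi_0$ that satisfy \eqref{eq:ef}. Moreover, for every compactly supported $F\in L^2((0,\infty)\times S^2)$,
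\begin{equation}\label{eq:LS}
 \int_S\Bigl|\iint F\psi_E\dd r\dd y\Bigr|^2\dd E\le C\|F\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\varphi=s^{-1}\varphi_0Z$ with real $\varphi_0\in C_c^\infty$ are total. So one of them has a spectral measure that is not singular. Put $u_z=(H-z)^{-1}\varphi$ and $m(z)=\langle\varphi,u_z\rangle$.

By \cite{LY}, on a complete manifold with $\Ric\ge0$ the heat kernel at $(t,x,x)$ is at most $C/\vol B(x,\sqrt t)$. For fixed $t$ this is bounded in $x$, by Lemma~\ref{lem:geom}. The volume of balls grows at most like $r^n$. Hence, with $\Lambda=(1+r)^{-n}$, the operator $\Lambda\e^{-H}$ is Hilbert--Schmidt. So is $G=\Lambda P$, for the spectral projection $P$ of $H$ on any bounded interval.

For a Hilbert--Schmidt operator $G$, the operator $G(H-E-\im\eta)^{-1}G^*$ converges in Hilbert--Schmidt norm as $\eta\downarrow0$, for almost every $E$ \cite[Theorem~6.1.9]{Ya}. The function $(1-P)(H-z)^{-1}$ is analytic inside the interval. Thus $\Lambda u_{E+\im\eta}$ converges in $L^2(M)$ for almost every $E$. The limit is $\Lambda u_E$, where $u_E=s^{-1}\psi_EZ$ solves $(-\Delta-E)u_E=\varphi$ and is smooth by elliptic regularity.

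Write $m=m(E+\im0)$. We can choose $I$, $S$ and $K$ such that, for $E\in S$,
\[
 \|\Lambda u_E\|\le K,\qquad |m|\le K,\qquad \Im m\ge1/K .
\]
Green's formula on a sublevel set of $r$ that contains the support of $\varphi$ gives
\[
 \sum_Y\Phi_Y(r)=\Im\int_{S^2}\overline{\psi_E}\,\psi_E'\dd y=\Im m .
\]
This proves \eqref{eq:ef}.

For \eqref{eq:LS} we may take $F$ real. Put $\tilde F=s^{-1}FZ$ and $x(E)=\langle\tilde F,u_E\rangle=\iint F\psi_E$. Since $H$ is real, $\Im\langle\tilde F,u_z\rangle=\langle\tilde F,(\Im(H-z)^{-1})\varphi\rangle$. The Cauchy--Schwarz inequality for the positive operator $\Im(H-z)^{-1}$ gives, almost everywhere,
\[
 |\Im x(E)|^2\le\Im m\cdot\Im\langle\tilde F,(H-E-\im0)^{-1}\tilde F\rangle .
\]
Hence $\int_S|\Im x|^2\dd E\le\pi K\|F\|^2$.

Now apply the same argument to $H+\langle\varphi,\cdot\rangle\varphi$. Its resolvent maps $\varphi$ to $u_z/(1+m(z))$, and $\Im\bigl(m/(1+m)\bigr)\le K$ on $S$. We obtain
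\[
 \int_S\Bigl|\Im\frac{x}{1+m}\Bigr|^2\dd E\le\pi K\|F\|^2 .
\]
Finally,
\[
 \Re x\,\Im m=\Im x\,\Re(1+m)-|1+m|^2\Im\frac x{1+m},
\]
so the two bounds together control $|x|$ on $S$.
\end{proof}

A single decoration works only in a narrow window of energies. The last lemma gives a bound proportional to the width of the window, which is what allows us to sum over the cells of a stage.

\begin{lemma}\label{lem:sieve}
Let $F$ be supported in $\{\varrho\le r\le\e\varrho\}$, with $\|F(r,\cdot)\|_{L^2(S^2)}\le1$ for all $r$. Let $J$ be a compact interval with $|J|\varrho\ge1$. Then, for either sign,
\[
 \int_S\,\sup_{\kappa\in J}\Bigl|\iint\e^{\pm\im\kappa r}r^{-1}F\psi_E\dd r\dd y\Bigr|^2\dd E\le C|J| .
\]
\end{lemma}

\begin{proof}
Denote the inner integral by $x(\kappa,E)$. By \eqref{eq:LS}, for every $\kappa$,
\[
 \int_S|x|^2\dd E\le C/\varrho,\qquad \int_S|\partial_\kappa x|^2\dd E\le C\varrho .
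\]
For each $E$, the fundamental theorem of calculus gives
\[
 \sup_{J}|x|^2\le\bigl(|J|^{-1}+\varrho\bigr)\int_J|x|^2\dd\kappa+\varrho^{-1}\int_J|\partial_\kappa x|^2\dd\kappa .
\]
Integrating over $S$, we obtain the bound $C(\varrho^{-1}+|J|)\le2C|J|$.
\end{proof}

\end{document}
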